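\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\usepackage[algo2e,vlined,ruled]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{conjecture}{Conjecture}
\newcommand{\EE}{\mathbb{E}}

\title{\Large Shannon's Edge-Coloring Theorem for Hypergraphs and\\ an Integral Version of the F\"uredi, Kahn, and Seymour Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A theorem of Shannon (1949) states that the edges of a multigraph of maximum degree $D$ can be partitioned into $\lfloor 3D/2\rfloor$ matchings. For hypergraphs with edges of size at most $k$, F\"uredi, Kahn, and Seymour (1993) proved a fractional analogue with the factor $k-1+1/k$. Alon and Kim (1997) conjectured that the same factor is asymptotically valid for integral partitions.

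We prove the exact statement for every rank and every degree: $\lfloor (k-1+1/k)D\rfloor$ matchings always suffice, and they can be found in deterministic polynomial time. For $k$-partite hypergraphs with $k\geq 5$, we improve the bound to $(k-1)D$. Both factors are optimal whenever $k-1$ is a prime power. The proofs rest on an elementary local search for coloring arbitrary graphs. It also shows that every graph with maximum degree $\Delta$ and clique number $\omega$ satisfies $\chi\leq\lceil\frac34(\Delta+1)+\frac14\omega\rceil$. The best previous bound of this form towards Reed's conjecture had $0.119$ in place of $\frac14$ and required $\Delta$ to be large.
\end{abstract}

\section{Introduction}

Partitioning the edges of a hypergraph into few matchings is a basic problem of combinatorics and scheduling. Let $H=(V,E)$ be a hypergraph. Throughout, edges are nonempty and parallel edges are allowed. The \emph{rank} of $H$ is the largest size of an edge, and the \emph{chromatic index} $\chi'(H)$ is the least number of matchings that partition $E$. If $H$ has rank $k$ and maximum degree $D$, then greedy coloring gives $\chi'(H)\leq k(D-1)+1$. For $k=2$, Shannon~\cite{Sha49} found the optimal bound $\lfloor 3D/2\rfloor$.

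For larger $k$, the right candidate comes from linear programming. A \emph{fractional matching} is a vector $x\in\mathbb{R}^E_{\geq0}$ with $\sum_{e\ni v}x(e)\leq1$ for all $v\in V$. Put
\[
g(k)\coloneqq k-1+\frac1k\enspace.
\]
F\"uredi, Kahn, and Seymour~\cite{FKS93} proved that the fractional matching LP has integrality gap at most $g(k)$ in rank $k$. By duality, this says that for every fractional matching $x$ there is a random matching $M$ with
\begin{equation}\label{eq:sampling}
\Pr[e\in M]\geq \frac{x(e)}{g(k)}\qquad\forall e\in E\enspace.
\end{equation}
They also conjectured a non-uniform version, with $g(|e|)$ in place of $g(k)$. Anegg, Angelidakis, and Zenklusen~\cite{AAZ21} showed that a simple rounding by exponential clocks achieves the denominator $|e|-(|e|-1)x(e)$. As $x(e)$ tends to $0$, this tends to the greedy factor $|e|$.

Taking $x\equiv1/D$ in~\eqref{eq:sampling} shows that the \emph{fractional} chromatic index is at most $g(k)D$. Since $g(2)=3/2$, this is a fractional Shannon theorem for hypergraphs, and the natural question is whether Shannon's theorem itself extends. The asymptotic form of this question is the case $t=k$ of a conjecture of Alon and Kim on hypergraphs in which any two edges share at most $t$ vertices.

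\begin{conjecture}[Alon and Kim~\cite{AK97}, case $t=k$]\label{conj:ak}
For every $k$ and $\varepsilon>0$, every $k$-uniform hypergraph $H$ of sufficiently large maximum degree $D$ satisfies $\chi'(H)\leq (g(k)+\varepsilon)D$.
\end{conjecture}

Already for $k=3$, where $g(3)=7/3$, the strongest published bound is $2.6791D$ for large $D$. It was obtained recently by Frederickson, Hao, and Kelly~\cite{FHK26} with the nibble method.

\subsection{Our contribution}

Our main result proves Conjecture~\ref{conj:ak} with no error term and no assumption on the degree.

\begin{theorem}\label{thm:main}
Let $k\geq2$, and let $H$ be a hypergraph of rank at most $k$ and maximum degree at most $D$. Then
\[
\chi'(H)\leq\left\lfloor\left(k-1+\frac1k\right)D\right\rfloor\enspace,
\]
and such an edge coloring can be computed in deterministic polynomial time.
\end{theorem}

Equality holds for a projective plane of order $k-1$ in which every line is repeated $D/k$ times.

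Theorem~\ref{thm:main} strengthens~\eqref{eq:sampling} to an integer decomposition. Let $x$ be a fractional matching such that $Dx$ is integral, and replace each edge $e$ by $Dx(e)$ parallel copies. The theorem gives $\lfloor g(k)D\rfloor$ matchings such that each edge $e$ lies in exactly $Dx(e)$ of them. The uniform distribution on these matchings satisfies~\eqref{eq:sampling}.

A hypergraph is \emph{$k$-partite} if its vertices can be split into $k$ classes so that each edge has exactly one vertex in each class. Here the integrality gap drops to $k-1$~\cite{Fur81,CL12}. For $k\geq5$ we obtain the integral counterpart, which for $k=2$ is K\H{o}nig's edge-coloring theorem.

\begin{theorem}\label{thm:partite}
Let $k\geq5$, and let $H$ be a $k$-partite hypergraph of maximum degree at most $D$. Then $\chi'(H)\leq(k-1)D$, and such an edge coloring can be computed in deterministic polynomial time.
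\end{theorem}

For equality, take the lines of a projective plane of order $k-1$ that avoid a fixed point, and repeat each of them $D/(k-1)$ times.

Both theorems are proved in Section~\ref{sec:hyper}. They follow from a coloring criterion for arbitrary graphs, presented in Section~\ref{sec:scheme}. The criterion also bears on Reed's conjecture~\cite{Ree98}, which asserts that $\chi\leq\lceil\frac12(\Delta+1)+\frac12\omega\rceil$ for every graph with maximum degree $\Delta$ and clique number $\omega$.

\begin{theorem}\label{thm:reed}
Every graph satisfies $\chi\leq\left\lceil\frac34(\Delta+1)+\frac14\omega\right\rceil$.
\end{theorem}

\subsection{Further discussion on prior work}

The factor $g(k)$ first appeared in F\"uredi's theorem on unweighted matchings~\cite{Fur81}. Chan and Lau~\cite{CL12} made the weighted bound of~\cite{FKS93} algorithmic. On the non-uniform side, Bansal and Harris~\cite{BH23} settled rank $3$ and obtained factors strictly below $|e|$ in general. These results produce one heavy matching or a distribution over matchings, and they do not bound the chromatic index. Alon and Kim~\cite{AK97} verified their conjecture for intersecting hypergraphs.

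Reed~\cite{Ree98} proved that $\chi\leq\lceil(1-\varepsilon)(\Delta+1)+\varepsilon\omega\rceil$ holds for all graphs with a very small $\varepsilon>0$, and King and Reed~\cite{KR16} gave a shorter proof. For sufficiently large $\Delta$, Hurley, de Joannis de Verclos, and Kang~\cite{HJK22} reached $\varepsilon=0.119$. All these proofs are probabilistic. The work closest to ours in method is that of Cranston and Rabern~\cite{CR15}, who showed by recoloring that $\chi\geq\Delta\geq13$ forces $\omega\geq\Delta-3$.

\subsection{Brief overview of techniques}

We consider colorings of all vertices but one, called the hole. We split the colors into small groups and minimize the number of edges whose ends have colors in the same group. By Brooks' theorem, the hole then forms a clique or an odd cycle with each group in which it sees no color twice, and it can be moved freely inside that clique or cycle. This part is classical. It originates in the partition arguments of Lov\'asz~\cite{Lov66} and Mozhan~\cite{Moz83}; see also~\cite{Rab13,CR15}.

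Our new step is to arrange such moves in a maximal tree of cliques and cycles, and to show that the vertices able to enter a given clique of the tree are pairwise adjacent. Otherwise, one colored vertex could be exchanged for two, as in Fajtlowicz's bound on the independence number~\cite{Faj84}. The difficulty is that the two vertices enter the clique under different colorings. The tree structure guarantees that all resulting conflicts can be removed by permuting colors on components. Double counting then produces a clique, or a blow-up of an odd cycle, that is large compared with the degrees of its vertices.

In the line graph of a hypergraph no such object exists. A large intersecting family without a common vertex has many pairs of edges that share several vertices, and these overlaps lower the degrees. The inequality that quantifies this goes back to~\cite{FKS93}.

\section{The recoloring scheme}\label{sec:scheme}

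In this section, $G$ is a simple graph and $d(v)$ is the degree of $v$. We fix $q$ colors and disjoint \emph{groups} of colors $C_1,\ldots,C_m$, of sizes $r_i\coloneqq|C_i|\geq2$. The groups need not cover all colors. For a vertex $v$, define
\begin{align*}
t(v)&\coloneqq\max\{d(v)-q,0\}\enspace,\\
s(v)&\coloneqq\text{the total size of the groups left after discarding the $t(v)$ largest ones}\enspace,
\end{align*}
where $s(v)=0$ if $t(v)\geq m$. For a weight function $w$, we write $w(U)\coloneqq\sum_{u\in U}w(u)$.

Let $\ell\geq5$ be odd. A \emph{ring} of length $\ell$ consists of disjoint vertex sets $F_j$ and vertices $b_j\in F_j$, for $j\in\mathbb{Z}_\ell$, such that
\begin{itemize}
\item $F_j\cup F_{j+1}$ is a clique for every $j$, and
\item no vertex of $F_j$ is adjacent to $b_{j'}$ when $j'\notin\{j-1,j,j+1\}$.
\end{itemize}
Its weight is $\sum_j w(F_j)$.

\begin{theorem}\label{thm:criterion}
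Let $w\colon V(G)\to\mathbb{R}_{>0}$ satisfy $w(v)s(v)\geq1$ for all $v$. Suppose that every clique has weight at most $1$. If some group has size $2$, suppose also that every ring of length $\ell$ has weight at most $(\ell-1)/2$. Then $G$ is $q$-colorable, and a $q$-coloring can be computed in polynomial time.
\end{theorem}

The hypotheses pass to induced subgraphs, since deleting vertices cannot decrease $s$. We may therefore assume for contradiction that $G$ is not $q$-colorable, but $G-v$ is for some vertex $v$.

A \emph{state} consists of a vertex $v$, called the \emph{hole}, and a proper $q$-coloring of $G-v$. In a given state, $V_i$ denotes the set of vertices whose color lies in $C_i$. We \emph{mark} one color in each group, and call a vertex marked if its color is. A state is \emph{optimal} if
\begin{enumerate}
\item[(i)] it has as many marked vertices as possible, and
\item[(ii)] subject to this, $\sum_i|E(G[V_i])|$ is as small as possible.
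\end{enumerate}
In any state, all $q$ colors appear on neighbors of the hole $v$. We call group $i$ \emph{tight} if $v$ has exactly $r_i$ neighbors in $V_i$. At most $t(v)$ groups fail to be tight, so
\begin{equation}\label{eq:tight}
\sum_{i\text{ tight}}r_i\geq s(v)\enspace.
\end{equation}
The \emph{cell} of a tight group $i$ is the vertex set of the component of $G[V_i\cup\{v\}]$ that contains $v$.

\begin{lemma}\label{lem:cell}
Let $Q$ be the cell of a tight group $i$ in an optimal state. Then $Q$ is a clique of size $r_i+1$, or $r_i=2$ and $Q$ induces an odd cycle. Moreover, let $u\in Q$. If we uncolor $u$ and give $Q-u$ any proper coloring from $C_i$, then we obtain an optimal state with hole $u$ in which $i$ is tight with cell $Q$.
\end{lemma}

\begin{proof}
Let $v$ be the hole, let $W\coloneqq V_i\cup\{v\}$, and let $u$ be a neighbor of $v$ in $V_i$. No other neighbor of $v$ has the color of $u$, so we can pass this color to $v$ and make $u$ the hole. This changes neither the number of marked vertices nor the set $W$. The new hole sees all colors, so it has at least $r_i$ neighbors in $W$. If it had more, the sum in~(ii) would have decreased. Hence the new state is optimal, and $i$ is tight in it.

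Repeating this step along paths shows that $G[Q]$ is $r_i$-regular. It is not $r_i$-colorable, as otherwise $G$ would be $q$-colorable. Brooks' theorem~\cite{Bro41} states that a connected graph of maximum degree $r$ is $r$-colorable unless it is complete or an odd cycle, which gives the first claim.

For the second claim, note that every proper coloring of $Q-u$ from $C_i$ uses each color exactly $(|Q|-1)/r_i$ times, and that the number of edges in $Q-u$ does not depend on $u$.
\end{proof}

We call the operation in Lemma~\ref{lem:cell} \emph{shifting the hole to $u$}. Algorithm~\ref{alg:tree} uses shifts to grow a family $\mathcal Q$ of cells. It maintains a vertex set $R$ and, for each $u\in R$, an optimal state $S_u$ with hole $u$.

\begin{algorithm2e}[ht]
Start from an optimal state $S_v$ with hole $v$, and set $R=\{v\}$ and $\mathcal Q=\emptyset$\;
\While{for some $u\in R$, a tight group $i$ of $S_u$ has a cell $Q$ with $Q\cap R=\{u\}$}{
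 For each $u'\in Q-u$, obtain $S_{u'}$ from $S_u$ by shifting the hole to $u'$\;
 Add $Q$ to $\mathcal Q$ as a cell of \emph{type} $i$, and set $R=R\cup Q$\;
}
\caption{Growing a tree of cells}
\label{alg:tree}
\end{algorithm2e}

By construction,
\begin{equation}\label{eq:size}
|R|=1+\sum_{Q\in\mathcal Q}(|Q|-1)\enspace.
\end{equation}
In the next lemma, $p_Q(u)$ is the vertex through which one leaves $Q$ when walking in the tree towards $u$.

\begin{lemma}\label{lem:tree}
There are vertices $p_Q(u)\in Q$, for $Q\in\mathcal Q$ and $u\in R$, such that the following holds in each state $S_u$.
\begin{enumerate}
\item[(a)] Every vertex outside $R$ has the same color as in the initial state.
\item[(b)] The sets $Q-p_Q(u)$, for $Q\in\mathcal Q$, partition $R-u$.
\item[(c)] If $Q$ has type $i$, then $Q-p_Q(u)$ is the vertex set of a component of $G[V_i]$.
\end{enumerate}
\end{lemma}

\begin{proof}
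We use induction on the number of iterations. Suppose a cell $Q^*$ of type $i$ is added at $u^*$, and let $R$ and $\mathcal Q$ denote the sets before this iteration. Property~(a) is clearly preserved.

For $u\in R$, put $p_{Q^*}(u)\coloneqq u^*$. By~(a)--(c), each component of $G[V_i]$ lies inside or outside $R$, and those outside $R$ are the same in all states $S_u$ with $u\in R$. The set $Q^*-u^*$ induces a clique or a path, so it is such a component in $S_{u^*}$. It is therefore one in $S_u$ as well, and (b) and~(c) persist for $u$.

For $u\in Q^*-u^*$, put $p_{Q^*}(u)\coloneqq u$, and $p_Q(u)\coloneqq p_Q(u^*)$ for $Q\in\mathcal Q$. The shift from $S_{u^*}$ to $S_u$ replaces the component $Q^*-u^*$ of $G[V_i]$ by $Q^*-u$. It leaves all other components, in all groups, unchanged. This gives (b) and~(c) for $u$.
\end{proof}

Now consider the final family $\mathcal Q$. Let $u\in R$, and let $i$ be tight in $S_u$. Removing $u$ from the cell of $i$ leaves a component of $G[V_i]$. This component meets $R$, because the algorithm has stopped. By Lemma~\ref{lem:tree}, it equals $Q-p_Q(u)$ for a unique $Q\in\mathcal Q$ of type $i$. We then say that $u$ \emph{visits} $Q$. By Lemma~\ref{lem:cell}, in this case
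\begin{equation}\label{eq:visit}
\text{in $S_u$, the neighbors of $u$ in $V_i$ are exactly the neighbors of $p_Q(u)$ in $Q$.}
\end{equation}
Thus $u$ visits one cell for each tight group of $S_u$. If $u\in Q$, then $p_Q(u)=u$, and $u$ visits $Q$ by construction. The following lemma is the key step.

\begin{lemma}\label{lem:key}
Let $u$ and $x$ be distinct vertices that visit $Q$. If $p_Q(u)$ and $p_Q(x)$ are equal or adjacent, then $u$ and $x$ are adjacent.
\end{lemma}

\begin{proof}
Suppose that $u$ and $x$ are not adjacent. Let $i$ be the type of $Q$, and let $P\coloneqq Q-p_Q(u)$. We will modify $S_u$ to obtain a state with more marked vertices. Note that permuting the colors of a group on one of the components $Q'-p_{Q'}(u)$ preserves both properness and the number of marked vertices.

First, $x\notin P$. Otherwise $x=p_Q(x)$ would be a neighbor of $p_Q(u)$ in $Q$, and hence a neighbor of $u$ by~\eqref{eq:visit}. So $x$ lies in $Q''-p_{Q''}(u)$ for some cell $Q''\neq Q$. Since $x$ visits both $Q$ and $Q''$, the type of $Q''$ is not $i$. Permute the colors on $Q''-p_{Q''}(u)$ so that $x$ is unmarked.

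Next, apply~\eqref{eq:visit} to $x$. Together with Lemma~\ref{lem:tree}, it shows that $x$ has no neighbor in $V_i\setminus R$, a set that is the same in $S_x$ and $S_u$. It also shows that $x$ has at most one neighbor in each cell $Q'\neq Q$ of type $i$, namely $p_{Q'}(x)$. For each such $Q'$, permute the colors on $Q'-p_{Q'}(u)$ so that this component contains no marked neighbor of $x$. Now every marked neighbor of $u$ or $x$ in $V_i$ lies in $P$.

If $Q$ is a clique, let $z$ be the only marked vertex of $P$. Otherwise $Q$ is an odd cycle $b_0b_1\cdots b_{\ell-1}$, which we label so that $p_Q(u)=b_0$ and $p_Q(x)\in\{b_0,b_1\}$. By~\eqref{eq:visit}, the neighbors of $u$ and $x$ in $P$ lie in $\{b_1,b_2,b_{\ell-1}\}$. In this case, color $P$ so that its marked vertices are $b_1,b_3,\ldots,b_{\ell-2}$, and let $z\coloneqq b_1$.

In both cases, $z$ is the only marked vertex of $V_i$ that is adjacent to $u$ or $x$. Uncolor $z$, and give its color to both $u$ and $x$. The result is a state with hole $z$ and one more marked vertex, which contradicts~(i).
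\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
For $Q\in\mathcal Q$ of type $i$, let $r_Q\coloneqq r_i$, and let $N_Q$ be the set of vertices that visit $Q$. If $Q$ is a clique, then so is $N_Q$ by Lemma~\ref{lem:key}. Otherwise $r_Q=2$ and $Q$ is an odd cycle $b_0\cdots b_{\ell-1}$ with $\ell\geq5$. By Lemma~\ref{lem:key} and~\eqref{eq:visit}, the sets $F_j\coloneqq\{u\in N_Q\colon p_Q(u)=b_j\}$ then form a ring. In both cases, the hypotheses give $r_Q\,w(N_Q)\leq|Q|-1$. Using~\eqref{eq:tight} and~\eqref{eq:size}, we reach the contradiction
\[
|R|\leq\sum_{u\in R}w(u)s(u)\leq\sum_{Q\in\mathcal Q}r_Q\,w(N_Q)\leq\sum_{Q\in\mathcal Q}(|Q|-1)=|R|-1\enspace.
\]

To compute a coloring, insert the vertices one at a time, each new vertex being the hole. Run Algorithm~\ref{alg:tree} from the current state, whether or not it is optimal. All states $S_u$ then have the same values in (i) and~(ii). By the argument above, one of the following events must occur, and each is easy to detect.
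\begin{itemize}
\item Some hole misses a color, or a cell is $r_i$-regular but is neither a clique nor an odd cycle. We then complete the coloring, in the latter case by the algorithmic proof of Brooks' theorem~\cite{Lov75}.
\item A cell is not $r_i$-regular. We move the hole, as in Lemma~\ref{lem:cell}, to a nearest vertex whose degree in the cell is not $r_i$. This exposes a missing color or improves~(ii) without changing~(i).
\item Two vertices violate Lemma~\ref{lem:key}. Its proof then improves~(i).
\end{itemize}
After an improvement, we restart from the new state. This happens at most $(|V(G)|+1)(|E(G)|+1)$ times per inserted vertex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reed}]
Let $q\coloneqq\lceil(3(\Delta+1)+\omega)/4\rceil$. If $q>\Delta$, color greedily. Otherwise, take $\lfloor q/3\rfloor$ groups of size $3$. Every vertex $v$ satisfies
\[
s(v)\geq q-2-3(\Delta-q)\geq\omega\enspace,
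\]
so Theorem~\ref{thm:criterion} applies with $w\equiv1/\omega$.
\end{proof}

\section{The edge-coloring algorithm for hypergraphs}\label{sec:hyper}

We now apply Theorem~\ref{thm:criterion} to the line graph of $H$. Its vertices are the edges of $H$, and its cliques are the intersecting families. Let $q$ be the desired number of colors. By adding vertices of degree $1$, we may assume that $H$ is $k$-uniform. We repeatedly delete any edge that meets fewer than $q$ other edges, since such edges can be colored greedily at the end. We may thus assume that $H$ has an edge, and that $d(e)=q+t(e)$ for every edge $e$.

Define the \emph{overlap} of $e$ by
\[
o(e)\coloneqq\sum_{f\in E\colon f\cap e\neq\emptyset}(|e\cap f|-1)\enspace.
\]
The sum includes $f=e$, so $o(e)\geq k-1$. The degrees of the $k$ vertices of $e$ add up to $d(e)+1+o(e)$, and therefore
\begin{equation}\label{eq:budget}
t(e)+o(e)\leq kD-1-q\enspace.
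\end{equation}

Let $w$ be positive edge weights, and let $F$ be a nonempty intersecting family. Draw $e,f\in F$ independently with probabilities proportional to $w$, and put $\sigma(F)\coloneqq\EE[|e\cap f|]-1$. The inequality $w(e)w(f)\leq(w(e)^2+w(f)^2)/2$ gives the following.

\begin{fact}\label{fact:energy}
$\sigma(F)\,w(F)^2\leq\sum_{e\in F}w(e)^2o(e)$. In particular, if $w(e)o(e)\leq\gamma$ for all $e\in F$, then $\sigma(F)\,w(F)\leq\gamma$.
\end{fact}

For a vertex $x$ covered by $F$, let $F_x\coloneqq\{e\in F\colon x\in e\}$, and define
\[
\pi_x\coloneqq\Pr[x\in e]\enspace,\qquad \pi_{xz}\coloneqq\Pr[x,z\in e]\enspace,\qquad \rho_x\coloneqq\sigma(F_x)=\frac{1}{\pi_x^2}\sum_{z\neq x}\pi_{xz}^2\enspace.
\]
Furthermore, let $\sigma_x\coloneqq\EE[(|e\cap f|-1)\mathbf 1_{x\in e}]$, and let $\mu_x$ be the sum of $\pi_z^2$ over all $z\neq x$ with $\pi_{xz}>0$. Note that
\begin{equation}\label{eq:sums}
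\sum_x\pi_x^2=1+\sigma(F)\enspace,\qquad\sum_x\sigma_x=k\,\sigma(F)\enspace,\qquad\pi_x^2\rho_x\leq\sigma_x\enspace,
\end{equation}
where the inequality holds because $\pi_x^2\rho_x=\EE[(|e\cap f|-1)\mathbf 1_{x\in e\cap f}]$.

Part~(b) of the next lemma is the bound on average intersections that goes back to~\cite{FKS93}. We include a proof, since we also need part~(a).

\begin{lemma}\label{lem:intersecting}
Let $F$ be an intersecting family of $k$-sets with no common vertex.
\begin{enumerate}
\item[(a)] Every vertex $x$ covered by $F$ satisfies $\rho_x\geq1/k$ and $1\leq(1-\rho_x)\pi_x+\sqrt{\rho_x\mu_x}$.
\item[(b)] $\sigma(F)\geq(k-1)/(k^2-k+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Some $b\in F$ avoids $x$. It meets every edge of $F_x$, so $\sum_{z\in b}\pi_{xz}\geq\pi_x$, and Cauchy--Schwarz gives $\rho_x\geq1/k$. Moreover, by~\eqref{eq:sums} and Cauchy--Schwarz,
\[
\pi_x^2\rho_x+\pi_x-\pi_x^2\leq\sigma_x+\pi_x-\pi_x^2=\sum_{z\neq x}\pi_{xz}\pi_z\leq\pi_x\sqrt{\rho_x\mu_x}\enspace.
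\]
Dividing by $\pi_x$ proves~(a).

For~(b), write $\sigma=\sigma(F)$ and suppose that $\sigma<(k-1)/(k^2-k+1)$. By~\eqref{eq:sums}, some $x$ has $\rho_x\leq k\sigma/(1+\sigma)<1-1/k$. Since also $\rho_x\geq1/k$, we have $1-\rho_x+\rho_x^2\leq(k^2-k+1)/k^2$. Now~(a), Cauchy--Schwarz, and $\pi_x^2+\mu_x\leq1+\sigma$ yield the contradiction
\[
1\leq\left((1-\rho_x)^2+\rho_x\right)\left(\pi_x^2+\mu_x\right)\leq\frac{k^2-k+1}{k^2}\,(1+\sigma)<1\enspace.\qedhere
\]
\end{proof}

In rank $3$ we will use groups of size $2$, so we must also control rings. The following lemma is proved by a case analysis in Appendix~\ref{sec:rings}.

\begin{lemma}\label{lem:rings}
Let $H$ be $3$-uniform with maximum degree at most $D$. Let $w$ be positive edge weights with $w(e)o(e)\leq2/7$ and $w(e)\leq1/(D-1+2o(e))$ for all $e$. Then every ring of length $\ell$ in the line graph of $H$ has weight at most $(\ell-1)/2$.
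\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $k=2$ is Shannon's theorem, whose proof is algorithmic. So let $k\geq3$, and put
\[
n\coloneqq k^2-k+1\enspace,\qquad q\coloneqq\lfloor nD/k\rfloor\enspace,\qquad\gamma\coloneqq(k-1)/n\enspace.
\]
From $kq\geq nD-(k-1)$ we get $k^2q>n(kD-1)$. As $k^2/n=1+\gamma$, inequality~\eqref{eq:budget} gives
\begin{equation}\label{eq:budget2}
t(e)+o(e)\leq\gamma q\enspace.
\end{equation}
Since $o(e)\geq k-1$, it follows that $q\geq n\geq7$. We can therefore partition all $q$ colors into groups as follows.
\begin{itemize}
\item If $k=3$, use groups of size $2$ and at most one group of size $3$.
\item If $k\geq4$, use groups of size $3$ and at most two groups of size $4$.
\end{itemize}
No group has more than $k$ colors, so $s(e)\geq q-kt(e)$. Because $\gamma k<1$, inequality~\eqref{eq:budget2} implies $\gamma s(e)\geq o(e)>0$. Hence $w(e)\coloneqq1/s(e)$ is well defined and satisfies
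\begin{equation}\label{eq:wo}
w(e)o(e)\leq\gamma\enspace.
\end{equation}

We need a second lower bound on $s(e)$. If $k=3$, then~\eqref{eq:budget} and $3q\geq7D-2$ give
\begin{equation}\label{eq:s3}
s(e)\geq q-2t(e)-1\geq3q-6D+1+2o(e)\geq D-1+2o(e)\enspace.
\end{equation}
If $k\geq4$, then~\eqref{eq:budget} and $q>g(k)D-1$ give
\[
s(e)\geq q-3t(e)-2\geq4q-3kD+1+3o(e)>\left(k-4+\frac4k\right)D-3+3o(e)\enspace.
\]
In both cases $s(e)\geq D$.

Let $F$ be an intersecting family. If its edges have a common vertex, then $|F|\leq D$, and so $w(F)\leq1$. Otherwise $\sigma(F)\geq\gamma$ by Lemma~\ref{lem:intersecting}, and $w(F)\leq1$ follows from Fact~\ref{fact:energy} and~\eqref{eq:wo}. Groups of size $2$ occur only for $k=3$, where $\gamma=2/7$. In that case Lemma~\ref{lem:rings} applies by~\eqref{eq:wo} and~\eqref{eq:s3}. Theorem~\ref{thm:criterion} now provides the coloring.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partite}]
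Let $q\coloneqq(k-1)D$. Inequality~\eqref{eq:budget} reads $t(e)+o(e)\leq D-1$, so $D\geq k$ and $q\geq20$. Partition the colors into groups of size $3$ and at most two groups of size $4$. Then
\[
s(e)\geq q-4t(e)\geq(k-1)o(e)\qquad\text{and}\qquad s(e)\geq q-3t(e)-2\geq(k-4)D+3o(e)\enspace.
\]
Let $w(e)\coloneqq1/s(e)$. By Theorem~\ref{thm:criterion}, it suffices to rule out an intersecting family $F$ with $w(F)>1$. Such a family has no common vertex, because $s(e)\geq D$. By Fact~\ref{fact:energy}, it satisfies $\sigma\coloneqq\sigma(F)<1/(k-1)$.

Choose a vertex class $U$ with $\sum_{x\in U}\pi_x^2\geq(1+\sigma)/k>\sigma$. Every edge has exactly one vertex in $U$, so $\sum_{x\in U}\sigma_x=\sigma$. By~\eqref{eq:sums}, some $x\in U$ covered by $F$ has $\rho\coloneqq\rho_x<1$. No other vertex of $U$ shares an edge with $x$, so $\mu_x\leq(1+\sigma)(1-1/k)<1$. Lemma~\ref{lem:intersecting}(a) now gives $1-\sqrt\rho\leq(1-\rho)\pi_x$, that is, $\pi_x\geq1/(1+\sqrt\rho)$.

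On the other hand, by Cauchy--Schwarz with $|F_x|\leq D$, and by Fact~\ref{fact:energy},
\[
w(F_x)=\sum_{e\in F_x}w(e)^2s(e)\geq(k-4)D\sum_{e\in F_x}w(e)^2+3\sum_{e\in F_x}w(e)^2o(e)\geq(k-4+3\rho)\,w(F_x)^2\enspace.
\]
Consequently,
\[
w(F)=\frac{w(F_x)}{\pi_x}\leq\frac{1+\sqrt\rho}{k-4+3\rho}\leq1\enspace.
\]
The last step uses $\rho<1$ if $k\geq6$, and $\rho\geq1/5$ if $k=5$. This contradicts the choice of $F$.
\end{proof}

\section{Conclusion}

We have shown that the factor $k-1+1/k$ of F\"uredi, Kahn, and Seymour holds without loss for partitions into matchings, and that a local search attains it without solving any linear program. Some natural questions are not answered by our argument.

Theorem~\ref{thm:main} depends only on the largest edge size, and we do not prove the non-uniform conjecture studied in~\cite{FKS93,AAZ21}. Its integral counterpart would be the inequality
\[
\chi'(H)\leq\max_{v\in V}\sum_{e\ni v}g(|e|)\enspace.
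\]
The obstacle for our method is that the hole may move to a large edge surrounded by small ones, where $s(e)$ can be $0$.

Theorem~\ref{thm:partite} leaves out $k=3$ and $k=4$, and Theorem~\ref{thm:reed} gives half of the saving that Reed's conjecture predicts. Both limitations arise because one repeated color around the hole makes us discard a whole group. A way to use groups that are not tight could improve both results.

\appendix
\section{Bounding the weight of rings in rank three}\label{sec:rings}

In this section we prove Lemma~\ref{lem:rings}, whose hypotheses we assume throughout. We write $ab$ for the pair $\{a,b\}$, and begin with two simple bounds.

\begin{fact}\label{fact:pair}
A family of edges that all contain a given pair has weight at most $2/7$. If there are at most $1$, $2$, $3$, or $4$ possibilities for the third vertex, then its weight is at most $1/7$, $4/21$, $3/14$, or $8/35$, respectively.
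\end{fact}

\begin{proof}
Such a family has $\sigma\geq1$, and $\sigma\geq1+1/j$ if there are at most $j$ possible third vertices. Apply Fact~\ref{fact:energy}.
\end{proof}

\begin{fact}\label{fact:star}
Let $Z$ be a set of at most four vertices, and let $x\notin Z$. A family of edges that all contain $x$ and meet $Z$ has weight at most $2/3$.
\end{fact}

\begin{proof}
Split the family according to a vertex in $Z$, into classes of sizes $a_1,\ldots,a_4\geq0$ with $\sum_j a_j\leq D$. An edge $e$ in class $j$ has $o(e)\geq a_j+1$. The weight is therefore at most $\sum_j a_j/(D+2a_j)$, which is at most $2/3$ by concavity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rings}]
Consider a ring with classes $F_j$ and distinguished edges $b_j$. We claim that any two consecutive classes $F\coloneqq F_j$ and $F'\coloneqq F_{j+1}$, with union $K$, satisfy
\begin{equation}\label{eq:claim}
w(K)+\tfrac12\min\{w(F),w(F')\}\leq1\enspace.
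\end{equation}
This implies the lemma. Indeed, let $\alpha$ be the weight of a lightest class, and split the other classes into $(\ell-1)/2\geq2$ consecutive pairs. The weight of the ring is then at most $\alpha+\frac{\ell-1}2(1-\frac\alpha2)\leq\frac{\ell-1}2$.

Note that~\eqref{eq:claim} holds if $w(K)\leq4/5$. It also holds if $w(K)\leq6/7$ and one of $F,F'$ has weight at most $2/7$.

Let $Y\coloneqq b_{j-1}\setminus b_{j-2}$ and $Y'\coloneqq b_{j+2}\setminus b_{j+3}$. These sets have at most two vertices each. By the definition of a ring, the edges of $F$ meet $Y$ and avoid $Y'$, while the edges of $F'$ meet $Y'$ and avoid $Y$. Call $e\setminus(Y\cup Y')$ the \emph{trace} of $e\in K$, and let $T$ and $T'$ be the sets of traces of $F$ and $F'$. Every trace has at most two vertices, and every member of $T$ meets every member of $T'$.

\paragraph{Case 1: the members of $T$, or those of $T'$, have a common vertex.}
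By symmetry, suppose that all members of $T'$ contain $x$. By Fact~\ref{fact:star}, the edges of $K$ containing $x$ have weight at most $2/3$. We may thus assume that some member of $T$ avoids $x$. Then all members of $T'$ are pairs.

Suppose first that $T'$ has two members $xb$ and $xc$. The only trace avoiding $x$ is then $bc$, and hence $T'=\{xb,xc\}$. The edges with trace $bc$ have their third vertex in $Y$, so $w(K)\leq\frac23+\frac4{21}=\frac67$. Each edge of $F'$ consists of $x$, a vertex of $\{b,c\}$, and a vertex of $Y'$. Thus $\sigma(F')\geq1$, so $w(F')\leq2/7$, and~\eqref{eq:claim} follows.

Now suppose that $T'$ consists of a single pair $X=x_1x_2$. Then $w(F')\leq4/21$, and it suffices to prove that $w(F)\leq5/7$. Write $Y=\{y_1,y_2\}$, adding a dummy vertex if necessary. Every edge of $F$ meets both $X$ and $Y$. Call it \emph{inner} if it is contained in $X\cup Y$, and \emph{outer} otherwise. An outer edge contains exactly one of the four pairs $x_ay_b$. If outer edges occur on two disjoint such pairs, then all outer edges on these two pairs have the same third vertex, because $F$ is intersecting.
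\begin{itemize}
\item Suppose that this happens, say for $x_1y_1$ and $x_2y_2$. Each of these pairs has at most three possible third vertices in $F$. So the edges of $F$ containing one of them have weight at most $2\cdot\frac3{14}$, and they include all inner edges. The remaining edges are outer edges on $x_1y_2$ or $x_2y_1$. They have weight at most $\frac27$ if only one of these pairs occurs, and at most $2\cdot\frac17$ if both do. Hence $w(F)\leq5/7$.
\item Otherwise, there are two intersecting pairs of the form $x_ay_b$ such that every outer edge contains one of them. Only one triple of $X\cup Y$ contains neither pair. Hence $w(F)\leq\frac27+\frac27+\frac17=\frac57$.
\end{itemize}

\paragraph{Case 2: neither the members of $T$ nor those of $T'$ have a common vertex.}
A singleton in one of $T,T'$ would be common to all members of the other. So all traces are pairs, and we regard $T$ and $T'$ as graphs.

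If one of them has no two disjoint edges, then it is a triangle, and the other is contained in this triangle. The third vertex of each edge of $K$ lies in $Y\cup Y'$, so $w(K)\leq3\cdot\frac8{35}<\frac45$.

Otherwise, we can name vertices so that $ab,cd\in T$ and $ac,bd\in T'$, with $a,b,c,d$ distinct. The edges of $F$ with traces $ab$ or $cd$ all have the same third vertex, because $F$ is intersecting. So they have total weight at most $2/7$. The same holds for the edges of $F'$ with traces $ac$ or $bd$. Any further member of $T$ or of $T'$ is $ad$ or $bc$.
\begin{itemize}
\item Suppose that both $T$ and $T'$ have a further member. Since $ad$ and $bc$ are disjoint, only one of them occurs in $T\cup T'$. Hence $w(K)\leq\frac47+\frac8{35}=\frac45$.
\item Otherwise, by symmetry, $T=\{ab,cd\}$ and $w(F)\leq2/7$. The edges of $F'$ with traces $ad$ or $bc$ have weight at most $2/7$, since either only one of these traces occurs, or all these edges have the same third vertex. Hence $w(K)\leq6/7$.
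\end{itemize}
This proves~\eqref{eq:claim} in all cases.
\end{proof}

\end{document}
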